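\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{fac}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathrm O}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cB}{\mathscr B}
\newcommand{\cO}{\mathscr O}
\newcommand{\cP}{\mathscr P}
\newcommand{\cX}{\mathscr X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Tr}{Tr}

\title[Del Pezzo surfaces with a Brauer--Manin obstruction]{On the number of all del Pezzo surfaces of degree four with a Brauer--Manin obstruction}
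\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There are about $H^{30}$ pairs of integral quadratic forms in five variables with coefficients bounded by $H$. We show that asymptotically $C_0H^{20}/\sqrt{\log H}$ of them, with $C_0>0$, define a del Pezzo surface with a Brauer--Manin obstruction to the Hasse principle. For almost all of these surfaces, the pencil of quadrics has no rational singular member. Under the conjecture of Colliot-Th\'el\`ene and Sansuc, the same formula counts all counterexamples to the Hasse principle.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how often the Brauer--Manin obstruction makes the Hasse principle fail in the family of all del Pezzo surfaces of degree four over $\Q$. Such a surface $X\subset\mathbb P^4$ is given by
\[
Q_1(t)=Q_2(t)=0,
\]
with quadratic forms $Q_1,Q_2\in\Z[t_0,\dots,t_4]$. Let $A$ and $B$ be their Hessian matrices. Then $X$ is a smooth surface if and only if the binary quintic
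\[
f(x,y)=\det(xA+yB)
\]
has non-zero discriminant. In this case we call the pair $(Q_1,Q_2)$ \emph{smooth}. Its \emph{height} is the largest absolute value of its thirty coefficients. Let $R_{\Br}(H)$ be the number of smooth pairs of height at most $H$ such that $X(\A)\neq\emptyset$ and $X(\A)^{\Br}=\emptyset$, where $\A$ is the ring of adeles of $\Q$.

\begin{theo}\label{main}
There is a constant $C_0>0$ such that
\[
R_{\Br}(H)\sim C_0\,\frac{H^{20}}{\sqrt{\log H}}\qquad(H\to\infty).
\]
For all but $O(H^{20}/\log H)$ of the pairs counted, $f$ is the product of an irreducible quadratic form and an irreducible cubic form.
\end{theo}

The constant is described in \eqref{CtauS} and \eqref{C0}. The classical counterexample of Birch and Swinnerton-Dyer lies on two rational quadrics of rank four. By the second assertion, examples of that kind have density zero among the obstructed surfaces.

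Let $R(H)$ count the smooth pairs of height at most $H$ that violate the Hasse principle. Theorem~\ref{main} gives an unconditional lower bound for $R(H)$. We do not prove the matching upper bound unconditionally. It follows from the conjecture of Colliot-Th\'el\`ene and Sansuc, whose present status is described in \cite{CTS}.

\begin{theo}\label{cond}
Suppose that the Brauer--Manin obstruction is the only obstruction to the Hasse principle for del Pezzo surfaces of degree four over $\Q$. Then $R(H)\sim C_0H^{20}/\sqrt{\log H}$.
\end{theo}

A positive proportion of all pairs is everywhere locally soluble \cite{BBL}. A more informative comparison is with the number $R_{\rm nc}(H)$ of smooth, everywhere locally soluble pairs of height at most $H$ for which $\Br X\neq\Br\Q$.

\begin{prop}\label{nc}
There is a constant $C_1>0$ such that $R_{\rm nc}(H)\sim C_1H^{20}$.
\end{prop}

Earlier counting results concern special subfamilies. Jahnel and Schindler proved that the counterexamples are Zariski dense in the moduli scheme \cite{JS1}. In \cite{JS2}, which is our starting point, they obtained an asymptotic expansion for a two-parameter family of Birch--Swinnerton-Dyer type. Mitankin and Salgado \cite{MS} studied a family with a conic bundle. There are related results for Ch\^atelet surfaces by de la Bret\`eche and Browning \cite{BB} and for diagonal quartic surfaces by Santens \cite{Sa}. Bright \cite{Bri} gave general conditions under which the obstruction has density zero. For the full family of cubic surfaces, Browning and Zanoli \cite{BZ} showed that the Hasse principle almost always holds, and O'Dorney \cite{OD} bounded the number of surfaces with non-generic Galois action. We know of no degree $d\le4$ for which even the exponent of $H$ had been determined in the full family of del Pezzo surfaces of degree $d$.

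The shape of Theorem~\ref{main} has a short explanation. A non-constant Brauer class comes from a quadric of rank four in the pencil, defined over a quadratic algebra $K$. We write this quadric as $\varphi\circ g$, where $\varphi$ is a quaternary form over $K$ and $g$ is a $4\times5$ matrix. The matrix $g$ has forty integer coordinates of size $\sqrt H$, which accounts for $H^{20}$. An obstruction essentially forces a certain element $n(g)\in K$ to avoid half of the primes of $K$. If $K$ is a field, this costs a factor $\sqrt{\log H}$.

There are two main difficulties. First, the discriminant of $K$ may be as large as $H^{10}$, and then one cannot count matrices $g$. In that range we fix $f$ and use a bound for orbital integrals in which the resultant of the two factors of $f$ hardly appears. Second, the norm of $n(g)$ has degree twenty, and a sieve gives only an upper bound. We use this upper bound to show that every limit distribution of the sifted set has a bounded density. Adelic mixing shows that the density is invariant under $\SL_5$. Duality of lattices then leads from five vectors to three, and from three to one, where Siegel's formula applies.

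Several ingredients have well-known models. Singular symmetric matrices over $\Z$ were counted by Eskin and Katznelson \cite{EK}. Integration over successive corners of a matrix is the Dixon--Anderson method for Selberg integrals. Averaging over a group is used as in Bhargava's work \cite{Bh1}, and orthogonal lattices as in Schmidt's \cite{Sch}. The idea that many prime factors force equidistribution goes back to Hooley \cite{Ho}.

Section~\ref{sec2} contains the local analysis of the Brauer class. Section~\ref{sec3} disposes of quadratic factors of large height, and Section~\ref{sec4} gives uniform upper bounds for the others. Section~\ref{sec5} proves the equidistribution theorem. In Section~\ref{sec6} we deduce Theorem~\ref{main} and Proposition~\ref{nc}.

We write $|h|$ for the largest absolute value of a coefficient of $h$. Implied constants may depend on $\eps$ and on similar exponents. In Section~\ref{sec5}, and for a fixed type in Section~\ref{sec6}, they may also depend on the type $\tau$ defined below.

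\section{Local solubility and evaluation of the Brauer group}\label{sec2}

Let $q$ be a primitive integral binary quadratic form of non-zero discriminant, taken up to sign. Let $K$ be its \'etale algebra, which is a quadratic field or $\Q\times\Q$. We fix a root $(\theta_1,\theta_2)\in K^2$ of $q$ such that $\theta_1,\theta_2$ is a $\Q$-basis of $K$. A place $w$ of $K$ above a place $v$ of $\Q$ is a field factor $K_w$ of $K\otimes\Q_v$.

\begin{defi}
A \emph{type} $\tau$ consists of $q$ and an isometry class of quadratic forms on $V=K^4$ with a representative
\[
\varphi(z)=z_1z_2-a(z_3^2-Dz_4^2).
\]
Here $a\in K^\times$, and $D$ is a squarefree integer that is a non-square in every factor of $K$. We fix such a representative. We write $b(z,z')=\varphi(z+z')-\varphi(z)-\varphi(z')$, and $\OO$ for the orthogonal group of $\varphi$, regarded as a group over $\Q$.

Put $W=\operatorname{Hom}(\Q^5,V)=V^5$. An element $g\in W$ has \emph{rank four} if its columns span $V$ over $K$. A pair $(Q_1,Q_2)$ is \emph{of type $\tau$} if $\theta_1Q_1+\theta_2Q_2=\varphi\circ g$ for some $g$ of rank four.
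\end{defi}

In this situation $q$ divides $f$, the possible $g$ form one free $\OO(\Q)$-orbit, and $X$ is the surface $X_g:\varphi(gt)=0$. We use the following description of the Brauer group \cite[Section 3, in particular Theorem 3.4]{VAV}.

\begin{fac}\label{VAV}
For a smooth pair of type $\tau$, the quaternion algebra
\[
\alpha=\bigl(D,\ N_{K/\Q}(z_1(gt))/t_0^2\bigr)
\]
belongs to $\Br X$. If a smooth pair has $X(\A)\ne\emptyset$, then every non-zero element of $\Br X/\Br\Q$ arises in this way from some type.
\end{fac}

In \cite{VAV}, the classes are indexed by the degree two subschemes of $\{f=0\}$ over which the discriminant of the singular quadric is a non-square represented by a rational number $D$. By the Hasse--Minkowski theorem, that quadric has the above shape.

Let $R_\tau(H)$ count the smooth pairs of type $\tau$ and height at most $H$ for which $X(\A)\neq\emptyset$ and $\alpha$ obstructs the Hasse principle. If $f=qc$ with $c$ irreducible, then the pair has at most one type. Hence
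\begin{equation}\label{sumtypes}
R_{\Br}(H)=\sum_\tau R_\tau(H)+O(E(H)),
\end{equation}
where $E(H)$ counts the smooth pairs of height at most $H$ with $f=qc$ and $c$ reducible.

For a non-zero isotropic vector $z\in K_w^4$, we define $e_w(z)\in\{\pm1\}$. If $D$ is a square in $K_w$, then $e_w(z)=1$. Otherwise $z_1$ or $z_2$ is non-zero, and $e_w(z)$ is the Hilbert symbol $(D,z_1)_w$ or $(D,az_2)_w$. The two agree when both are defined, so $e_w$ is locally constant. A smooth $X_g$ contains no vertex of a singular quadric of the pencil. The evaluation of $\alpha$ at $t\in X_g(\Q_v)$, written multiplicatively, is therefore
\[
\ev_v(g,t)=\prod_{w\mid v}e_w(gt).
\]
This makes sense for all $g\in W(\Q_v)$ with $X_g$ smooth. The set of values of $\ev_v(g,\cdot)$, possibly empty, is a locally constant function of such $g$, since the family is smooth and proper.

Put $\zeta=(z_3+z_4\sqrt D)/z_1$. For isotropic $z,z'$ with $z_1z_1'\neq0$, one has $b(z,z')=az_1z_1'N(\zeta-\zeta')$. By continuity,
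\begin{equation}\label{pairing}
e_w(z)e_w(z')=(D,a\,b(z,z'))_w\quad\text{whenever }b(z,z')\ne0 .
\end{equation}
Thus an isometry $s$ of $K_w^4$ multiplies $e_w$ by a constant $\kappa_w(s)$. For the reflection in a vector $u$, the constant is $(D,-a\varphi(u))_w$.

Let $\cP$ be the set of odd primes $p$ that split in $K$ and satisfy $(\frac Dp)=-1$. At every other odd prime that is unramified in $K$ and prime to $D$, we have $e_w=1$.

\begin{lem}\label{content}
Let $w\mid p\in\cP$ and $\lambda\in K_w^\times$. Let $N\subset K_w^4$ be a lattice that is unimodular for $\lambda^{-1}\varphi$. For isotropic $z\neq0$, let $k(z)$ be the largest $k$ with $z\in p^kN$. Then $e_w(z)=\pm(-1)^{k(z)}$, with a sign independent of $z$. The sign is $+$ if $a$ and $\lambda$ are units and $N=\Z_p^4$.
\end{lem}

\begin{proof}
In the last case, let $z$ be primitive with $z_1z_2\neq0$. Then $z_1z_2$ has even valuation and one of $z_1,z_2$ is a unit, so $e_w(z)=1$. Continuity and scaling give the claim. In general, $(N,\lambda^{-1}\varphi)$ is isometric to the standard lattice with $a=1$. By \eqref{pairing} with $z'$ fixed, this isometry changes $e_w$ by a constant factor.
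\end{proof}

It follows that $\kappa=\prod_w\kappa_w$ is a continuous character of $\OO(\A)$. By Hilbert reciprocity, it is trivial on $\OO(\Q)$.

Let $M$ be the Gram matrix of the columns of $g$ with respect to $b$. Let $\overline M$ be its conjugate over $\Q$, and put
\[
n(g)=\operatorname{tr}(\adj(M)\,\overline M)\in K .
\]
Over a field that splits $K$, we write $g=(g',g'')$, $\varphi\circ g=(Q',Q'')$ and $n=(n',n'')$. If $g'$ has rank four and its kernel is spanned by $v'$, then $n'(g)$ is a non-zero multiple of $Q''(v')$. Otherwise $n'(g)=0$.

\begin{defi}
Over an algebraically closed field of characteristic different from two, $g$ is \emph{good} if the following hold.

a) The map $g$ is injective, $g'$ and $g''$ have rank four, and $X_g$ is an integral surface.

b) At most one of the vertices $v',v''$ lies on $X_g$. If $v'$ does, then $Q'$ has rank three on the tangent hyperplane of $Q''$ at $v'$, and symmetrically for $v''$.
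\end{defi}

\begin{lem}\label{good}
The zero sets of $n'$ and $n''$ are distinct irreducible hypersurfaces. The elements that are not good lie in a closed subset of codimension at least two.
\end{lem}

\begin{proof}
The conditions on injectivity and rank fail in codimension at least two. Fix $g'$ of rank four. The cone $Q'=0$ has class group $\Z^2$, with hyperplane class $(1,1)$. The linear systems of classes $(1,0)$, $(2,0)$, $(1,1)$, $(1,2)$ have dimensions $1,2,4,7$. So the non-integral divisors of class $(2,2)$ form a family of dimension at most $8$. They come from a set of forms $Q''$ of dimension at most $10$, whereas the forms of rank four have dimension $14$. This deals with a).

For fixed $g'$, the function $n'$ is a quadratic form of rank four in $g''$. Hence $n'=0$ is irreducible. Given $Q''$ and a smooth point $v'$ on it, $Q'$ may be any non-degenerate form on the quotient by $v'$. A general such form does not vanish at $v''$ and satisfies b).
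\end{proof}

The split situation is defined over $\Z[1/2]$, independently of $\tau$. The Lang--Weil estimates therefore hold with absolute constants. Modulo a large prime $p$ at which $K$ is unramified and the form is unimodular, the classes that are not good have density $O(p^{-2})$. If $p$ splits in $K$, then the good classes at which $n$ is not a unit have density
\begin{equation}\label{density}
2/p+O(p^{-3/2}).
\end{equation}

\begin{lem}\label{inert}
There is an absolute constant $p_0$ with the following property. Let $p>p_0$ be unramified in $K$ and prime to $D$. Let $N_p=\prod_{w\mid p}N_w$ be unimodular for $\lambda^{-1}\varphi$, and use this form to define goodness and $n$. Suppose that $g\in N_p^5$ is good modulo $p$ and that $X_g$ is smooth.

a) There is a point $t\in X_g(\Q_p)$ such that $gt$ is primitive in each $N_w$.

b) The map $\ev_p(g,\cdot)$ is non-constant if and only if $p\in\cP$ and $n(g)$ is not a unit.
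\end{lem}

\begin{proof}
By Lang--Weil, the reduction has a smooth $\F_p$-point different from the vertices. Lifting it proves a).

For b), we may assume that $p\in\cP$. If $n(g)$ is a unit, then neither vertex lies on the reduction. So $gt$ is primitive in each $N_w$ for every primitive $t$ on $X_g$, and Lemma~\ref{content} shows constancy.

Now suppose that $p\mid Q''(v')$, where $v'\in\Z_p^5$ is a primitive vector in $\ker g'$. For $t=v'+pu$, the equations become
\[
Q'(u)=0,\qquad Q''(v')/p+l(u)+pQ''(u)=0,
\]
where $l$ is the differential of $Q''$ at $v'$. Modulo $p$, the form $l$ is non-zero on $\F_p^5/\langle v'\rangle$. If $p^2\nmid Q''(v')$, we choose a zero of $Q'$ with $l(u)\ne0$ and scale it. Otherwise we choose a point on the smooth conic $Q'=l=0$. In both cases we obtain a non-singular solution modulo $p$ with $g'u\ne0$. It lifts to a point with $k(g't)=1$ and $k(g''t)=0$. By Lemma~\ref{content}, the evaluation there differs from the one at the point in a).
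\end{proof}

\section{Quadratic factors of large height}\label{sec3}

The Brauer group plays no role in this section.

\begin{prop}\label{large}
Let $T\geq1$. The number of smooth pairs of height at most $H$ for which $f$ has a primitive quadratic factor $q$ with $|q|\geq T$ is $O(H^{20+\eps}/T)$. Moreover, $E(H)\ll H^{35/2+\eps}$.
\end{prop}

We first work over $F=\Q_v$, with constants independent of $v$. For a separable binary form $h$ of degree $e$, let $d(h)$ be the discriminant of its \'etale algebra, with $d(h)=1$ if $F=\R$. Put
\[
\iota_v(h)=|h|^{e-1}\,|d(h)/\disc h|^{1/2}.
\]
This is invariant under scaling and is $\gg1$. For primitive $h$ over $\Z_p$, it is the index of the order defined by $h$ in the maximal order. If $|h|\asymp|k|\asymp1$, then
\begin{equation}\label{iota}
\iota_v(hk)\asymp\iota_v(h)\iota_v(k)/|\Res(h,k)| .
\end{equation}
Let $\Sigma_j$ be the set of forms $k$ of degree $j$ with $|k|=1$, or with $\frac12\le|k|\le1$ if $F=\R$.

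\begin{lem}\label{res}
a) Let $h$ be separable of degree $e\le j+1\le5$, with $|h|\asymp1$. For $0<\sigma<1$,
\[
\int_{\Sigma_j}|\Res(h,k)|^{-\sigma}\,dk\ll\iota_v(h).
\]
b) Let $q$ be quadratic with $|q|\asymp1$. For $j\le3$ and $0<\sigma<\frac12$,
\[
\int_{\Sigma_j}\iota_v(k)\,|\Res(q,k)|^{-\sigma}\,dk\ll1 .
\]
\end{lem}

\begin{proof}
On a $p$-adic \'etale algebra, we give the maximal order volume one.

a) Let $E$ be the algebra of $h$, and let $\vartheta\in E^2$ be its root, scaled to have norm one in each factor. Then $|\Res(h,k)|\asymp|N_{E/F}k(\vartheta)|$. For $j=e-1$, the linear map $k\mapsto k(\vartheta)$ has determinant $\asymp\iota_v(h)^{-1}$ by Vandermonde's formula. For larger $j$, we multiply by a power of a bounded linear form $l$ with $|\Res(h,l)|\gg1$. Thus the image of the unit ball always has volume $\gg\iota_v(h)^{-1}$. The image measure then has density $O(\iota_v(h))$ and bounded support. Finally, $|N_{E/F}z|^{-\sigma}$ has bounded integral over a bounded set.

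b) After one of finitely many substitutions from $\SL_2(\Z)$, we may assume that $|k(1,0)|\gg1$. Then $k$ is a bounded multiple of the characteristic polynomial of a bounded element $\mu$ of one of $O(1)$ \'etale algebras $E$. The map from $\mu$ to its characteristic polynomial has Jacobian $\asymp|d(k)\disc k|^{1/2}\ll\iota_v(k)^{-1}$. Hence the integral is
\[
\ll\sum_E\int_{|\mu|\ll1}|N_{E/F}\,q(\mu,1)|^{-\sigma}d\mu .
\]
In each field factor of $E$, the bounded $\mu$ for which $q(\mu,1)$ has normalised absolute value at most $r$ have measure $O(r^{1/2})$. So the sum is bounded.
\end{proof}

For a pair $\xi=(A,B)$ of symmetric matrices over $F$, define the orbital integral
\[
I_v(\xi)=\vol\{\gamma\in\SL_5(F):|\gamma\xi|\le1\},
\]
where $\SL_5(\Z_p)$ has volume one.

\begin{lem}\label{orbital}
If $f=qc$ is separable, with $q$ quadratic and $c$ cubic, then
\[
I_v(\xi)\ll|\disc f|^{-\eps}\,|f|^{-2}\,\bigl(\iota_v(q)\iota_v(c)\bigr)^{1/2}.
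\]
\end{lem}

\begin{proof}
We may assume that $|f|\ll1$, since otherwise $I_v(\xi)=0$.

\emph{First step.} Over the algebraic closure, the pairs with given separable $f$ form a single $\SL_5$-orbit, with stabiliser of order $16$. The pull-back of the Leray form $d\xi/df$ to $\SL_5$ is a multiple of a fixed invariant form. The multiplier is a regular function of $f$ without zeros on $\{\disc f\neq0\}$, so it is a constant times a power of $\disc f$. It is invariant under scaling, because $\xi$ has $30$ coordinates and $f$ has six coefficients of degree five. So it is a rational constant. It therefore suffices to bound the Leray volume of the part of the fibre over $f$ that lies in the unit ball.

\emph{Second step.} Let $f_j$ be the determinant of the upper left $j\times j$ block $M_j$ of $xA+yB$, so that $f_5=f$. Write
\[
M_{j+1}=\begin{pmatrix}M_j&u\\u^{\sf T}&m\end{pmatrix},\qquad f_{j+1}=mf_j-u^{\sf T}\adj(M_j)\,u,
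\]
where $m$ and the entries of $u$ are linear forms. Fix $M_j$ and $f_{j+1}$ such that $\disc f_j$ and $\Res(f_{j+1},f_j)$ are non-zero. We claim that the solutions $(u,m)$ form at most $2^j$ families $u=u_0+M_jz$ with $z\in F^j$, and that each carries the Leray measure
\[
|2|^{-j}|\Res(f_{j+1},f_j)|^{-1/2}dz .
\]

This can be checked over the algebraic closure, with $M_j=\operatorname{diag}(l_1,\dots,l_j)$. Let $P_i=(-l_{i2},l_{i1})$ be the zero of $l_i$, and put $\omega_i=u_i(P_i)$. Then $du_i=\pm d\omega_i\,dz_i$ and
\[
f_{j+1}(P_i)=-\omega_i^2\prod_{k\ne i}l_k(P_i).
\]
This determines each $\omega_i$ up to sign, and $m$ is determined by $u$. Vandermonde's formula gives
\[
|df_{j+1}|=|\disc f_j|^{-1/2}\Bigl|dm\prod_i df_{j+1}(P_i)\Bigr|
=|2|^j|\Res(f_{j+1},f_j)|^{1/2}\Bigl|dm\prod_i d\omega_i\Bigr|,
\]
as claimed.

Evaluating $M_j$ at a bounded point where $f_j$ has size $\gg|f_j|$, we see that the $z$ with $|u|\ll1$ have volume $O(|f_j|^{-1})$. So, on a bounded set, the joint distribution of $f_1,\dots,f_5$ has density
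\begin{equation}\label{joint}
\ll\prod_{j=1}^4|\Res(f_{j+1},f_j)|^{-1/2}|f_j|^{-1}.
\end{equation}
As this is an estimate for fibre volumes, it applies to each individual $f$.

\emph{Third step.} Put $P(\xi)=\prod_{j\le4}\Res(f_{j+1},f_j)\disc f_j$. Over the algebraic closure, the second step allows us to prescribe general $f_1,\dots,f_4$. So $P$ does not vanish identically on any orbit with $\disc f\neq0$. Since $\SL_5(\Z)$ is Zariski dense, the Nullstellensatz provides $\gamma_1,\dots,\gamma_r\in\SL_5(\Z)$ such that a power of $\disc f$ lies in the ideal generated over $\Q$ by the $P(\gamma_i\xi)$. Thus every $\xi$ in the unit ball has $|P(\gamma_i\xi)|\gg|\disc f|^{O(1)}$ for some $i$.

The Leray measure is $\SL_5$-invariant. We may therefore restrict \eqref{joint} to the region where all four resultants are $\gg|\disc f|^{O(1)}$. At the cost of a factor $|\disc f|^{-\eps}$, we can then replace the exponent $\frac12$ by some $\sigma<\frac12$. The new integrand is homogeneous in $f_j$ of degree $-2j\sigma-1>-(j+1)$, so the radial integrals converge. It has degree $-4\sigma$ in $f$. After scaling $q$ and $c$ to norm one, we obtain $I_v(\xi)\ll|\disc f|^{-\eps}|f|^{-2}\mathscr I$, where
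\[
\mathscr I=\int_{\Sigma_1\times\dots\times\Sigma_4}|\Res(qc,f_4)\Res(f_4,f_3)\Res(f_3,f_2)\Res(f_2,f_1)|^{-\sigma}.
\]

\emph{Fourth step.} By Lemma~\ref{res} and the Cauchy--Schwarz inequality, the integral over $f_1$ and $f_2$ is $O(\iota_v(f_3)^{1/2})$. In the integral over $f_4$, we group the factors as $\Res(qf_3,f_4)\Res(c,f_4)$. Choose $\sigma'\in(\sigma,\frac12)$. H\"older's inequality, Lemma~\ref{res}.a) with exponent $\sigma/\sigma'$, and \eqref{iota} bound that integral by
\[
\ll\bigl(\iota_v(qf_3)\iota_v(c)\bigr)^{\sigma'}\ll\bigl(\iota_v(q)\iota_v(c)\iota_v(f_3)\bigr)^{1/2}|\Res(q,f_3)|^{-\sigma'}.
\]
Lemma~\ref{res}.b) now gives $\mathscr I\ll(\iota_v(q)\iota_v(c))^{1/2}$.
\end{proof}

For a primitive separable integral form $h$ of degree $e$, let $K_h$ be its \'etale algebra, $d_h$ the absolute discriminant of $K_h$, and $h_2(K_h)$ the order of the $2$-torsion of its class group. Put
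\[
\iota(h)=\prod_v\iota_v(h)=|h|^{e-1}d_h^{-1/2}.
\]

\begin{lem}\label{sums}
Summing over primitive separable quadratic and cubic forms, we have
\[
\sum_{|q|\le Y}\iota(q)\ll Y^{3+\eps},\qquad\sum_{|c|\le Y}h_2(K_c)\,\iota(c)\ll Y^{4+\eps}.
\]
\end{lem}

\begin{proof}
By the divisor bound, $O(Y^{1+\eps})$ forms $q$ have a given discriminant. A given algebra allows $O(Yd_q^{-1/2})$ discriminants. So the first sum is $\ll Y^{3+\eps}\sum_{d\ll Y^2}1/d$.

Fix a cubic algebra of absolute discriminant $d$. An order of index $j$ corresponds to one $\mathrm{GL}_2(\Z)$-class of forms $c$, with $|\disc c|=j^2d$. Such a form is $\SL_2(\R)$-equivalent to $|\disc c|^{1/4}c_\pm$, for one of two fixed forms $c_\pm$. These have no double root, so $|\gamma c_\pm|\gg|\gamma|$. Norm balls of radius $r$ in $\SL_2(\R)$ have volume $O(r^2)$. By packing, the class contains $O(Y^2/(j\sqrt d))$ forms with $|c|\le Y$.

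The Dirichlet series that counts orders by index is majorised by $\zeta(s)^3\zeta(2s)\zeta(3s-1)$, see \cite[Theorem 6.1]{DW}. Hence $O(Y^{2+\eps}d^{-1/2})$ forms belong to the given algebra, and the second sum is $\ll Y^{4+\eps}\sum_{d_c\ll Y^4}h_2(K_c)/d_c$, summed over algebras. The sum of $h_2$ over the cubic fields of absolute discriminant at most $y$ is $O(y)$, by the Davenport--Heilbronn theorem and \cite[Theorem 5]{Bh1}. For the other cubic algebras, genus theory gives $h_2\ll d^\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{large}]
Write $f=mqc$, with $m\in\Z$ and $q,c$ primitive. Then $|m||q||c|\ll H^5$.

We first count the $\SL_5(\Q)$-orbits of integral pairs with invariant $f$, using the standard description in \cite{Wo,BGW}. After a change of basis of the pencil, $\det A\neq0$. Then $\Q^5$ is free of rank one over $\Q[A^{-1}B]\cong K_f$, and $A$ is a trace form $\Tr(\delta zz')$. The class of $\delta$ modulo squares determines the $\mathrm{GL}_5(\Q)$-orbit. It also determines the $\SL_5(\Q)$-orbit, since $f$ is fixed and $-1$ has determinant $-1$.

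Up to squares and a factor depending only on $f$, the element $\delta$ is the discriminant of the singular quadric over $K_f$. That quadric keeps rank four modulo every prime not dividing $2\disc f$, so its discriminant has even valuation there. Hence there are $\ll H^\eps h_2(K_f)\ll H^{2\eps}h_2(K_c)$ orbits.

Fix an orbit, with representative $\xi$. For a small neighbourhood $\mathscr U$ of $1\in\SL_5(\R)$, the sets $(\mathscr U\times\SL_5(\widehat\Z))\gamma$ with $\gamma\in\SL_5(\Q)$ are disjoint. So the orbit contains
\[
\ll I_\infty(\xi/4H)\prod_pI_p(\xi)
\]
pairs of height at most $H$. If $p\nmid6\disc f$, we may take $\det A$ to be a unit. A lattice of covolume one on which $\xi$ is integral is then a self-dual module over the maximal order of $K_f\otimes\Q_p$. It is unique, so $I_p(\xi)=1$. At the other places we apply Lemma~\ref{orbital}. The product is
\[
\ll H^\eps\Bigl(\frac{H^5}{|q||c|}\Bigr)^2\bigl(\iota(q)\iota(c)\bigr)^{1/2}.
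\]

We sum over $m$, and over $|q|\asymp T_1$ and $|c|\asymp T_2$, where $T_1T_2\ll H^5$. By Lemma~\ref{sums}, the result is
\[
\ll H^{15+\eps}(T_1T_2)^{-3}\,T_1^3T_2^4\ll H^{20+\eps}/T_1 .
\]
There are $O(T_2^{3+\eps})$ reducible forms $c$, and they have $h_2(K_c)\ll H^\eps$. For them, the Cauchy--Schwarz inequality replaces $T_2^4$ by $T_2^{7/2}$, which gives $O(H^{35/2+\eps})$. Dyadic summation finishes the proof.
\end{proof}

\section{Uniform upper bounds}\label{sec4}

Let $\tau$ be a type. Constants in this section do not depend on it. Put $T=|q|$, $d=d_q$ and $i=(|\disc q|/d)^{1/2}$. Then $i\ll\iota(q)=T/\sqrt d$, and $i$ is the index of $\Z\theta_1+\Z\theta_2$ in the fractional ideal that it generates.

For each $w$, choose $\lambda_w\in K_w$ with $|\lambda_w|_w=\max_j|\theta_j|_w$, taking $\lambda_w=1$ when possible. With normalised absolute values, $\prod_w|\lambda_w|_w\asymp T$. Put $\varphi_w=\lambda_w^{-1}\varphi$.

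For finite $w$, let $N_w$ be a lattice that is maximal among those on which $\varphi_w$ is integral. We take $N_w=\cO_w^4$ when possible. All such lattices are isometric \cite[91:2]{OM}. For infinite $w$, we use the Euclidean norm in coordinates for which $\varphi_w=\sum\pm z_j^2$.

At an odd place, $N_w$ is the sum of a unimodular hyperbolic plane and a maximal binary lattice. So it has an orthogonal basis whose values have valuations $(0,0,0,0)$, $(0,0,0,1)$ or $(0,0,1,1)$. Writing $N_w^\#$ for the dual lattice, put
\[
\Delta=\prod_{w\text{ odd}}[N_w^\#:N_w],\qquad\omega(\tau)=\frac{i\,\gcd(\Delta,i^4)}{T^4\,\Delta}.
\]
The pattern $(0,0,0,1)$ occurs exactly above the odd primes that divide $D$ but not $d$. Hence $\Delta$ is a square, no fifth power of a prime divides it, and $D\mid2d\Delta$. By the Hasse--Minkowski theorem, $O((T\Delta)^\eps)$ types have given $q$ and $\Delta$. Lemma~\ref{sums} now shows, for small $\eps>0$, that
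\begin{equation}\label{summable}
\sum_\tau\omega(\tau)(T\Delta)^\eps<\infty .
\end{equation}

\begin{prop}\label{uniform}
a) There are $\ll T^{O(1)}\Delta^{-1+\eps}H^{20}$ pairs of type $\tau$ and height at most $H$.

b) There is an absolute $\delta>0$ such that, for $T\Delta\le H^\delta$, their number is $\ll\omega(\tau)(T\Delta)^\eps H^{20}$.

c) For the smooth pairs on which $\alpha$ has constant evaluation at every place, the bound in b) may be divided by $\sqrt{\log H}$. If $K=\Q\times\Q$, it may be divided by $\log H$.
\end{prop}

We give $[\OO]=\OO(\Q)\backslash\OO(\A)$ volume one. Let $U\subset\OO(\A)$ be the product of the stabilisers of the $N_w$ and of the set of real elements $u$ with $\|u^{\pm1}\|\le2$. For $s\in\OO(\A)$, consider the lattice of rank eight
\[
L_s=\{z\in V:s_w^{-1}z\in N_w\text{ for all finite }w\},
\]
with norm $\|s_\infty^{-1}z\|$. Let $\ell(s)$ be the length of its shortest non-zero vector. Comparing determinants gives
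\begin{equation}\label{covol}
\covol L_s\asymp d^2\Delta^{1/2}T^{-2}.
\end{equation}

\begin{lem}\label{mass}
a) One has $\vol(U)^{-1}\ll d^3\Delta^{3/2+\eps}$.

b) The set of $s\in[\OO]$ with $\ell(s)<r$ has volume $O(Tr^2)$. If $K$ is a field, then it has volume $O(Tr^4)$, and the vectors in $L_s$ of length at most a small constant times $T^{-1/4}$ lie on one $K$-line.
\end{lem}

\begin{proof}
a) Special orthogonal groups in at least three variables have Tamagawa number two \cite{We}, and every $N_w$ admits a reflection. So $\vol(U)\asymp d^{-3}\prod_w\vol(U_w\cap\mathrm{SO})$, where the local measures are attached to the form $\frac12\operatorname{tr}(Y^2)$ on the Lie algebra. Above $2$ and $\infty$, there are only finitely many local situations up to isometry. At the odd unimodular places, the volume is $1+O(Nw^{-2})$ and bounded below.

At another odd place, let $\nu_1,\dots,\nu_4$ be the valuations listed above. The Lie algebra elements $Y$ with $YN_w\subset N_w$ form a lattice of volume $Nw^{-\frac12\sum_{j<k}|\nu_j-\nu_k|}$. This equals $Nw^{-3/2}$ or $Nw^{-2}$. For a proportion $\gg1$ of them, $\det(1-Y)$ is a unit. The Cayley transform embeds these into $U_w$ and preserves measure. So the local volume is $\gg[N_w^\#:N_w]^{-3/2}$.

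b) Suppose that $K$ is a field. For $z\ne0$, let $\mathrm{ht}_s(z)=\prod_w\|s_w^{-1}z\|_w$, with the normalised norms attached to the $N_w$ and to the Euclidean structures. If $b(z,z')\ne0$, the product formula gives $\mathrm{ht}_s(z)\mathrm{ht}_s(z')\gg1/T$. Since $\varphi$ has Witt index one, all vectors of height below some $y_0\asymp T^{-1/2}$ lie on a single isotropic line.

Fix an isotropic line $Kz$, with stabiliser $P$. For $y\le y_0$, the set of $s\in[\OO]$ that admit a vector of height below $y$ is therefore the injective image of $P(\Q)\backslash\{s:\mathrm{ht}_s(z)<y\}$. The unipotent radical of $P$ has dimension two over $K$. By the Iwasawa decomposition, the volume of this set is proportional to $y^2$. So it is at most $(y/y_0)^2$. A vector of length $r$ in $L_s$ has height at most $r^2$, and the claims follow. If $K=\Q\times\Q$, we apply the same argument to each factor, where the height is at most $r$.
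\end{proof}

Let $\cB_H\subset W(\A)$ be the set of $g$ with the following properties. The columns of $g$ lie in $N_w$ for all finite $w$, and have norm at most a large constant times $\sqrt H$ at infinity. Moreover, $\varphi\circ g=\theta_1Q_1+\theta_2Q_2$, where the $Q_j$ have coefficients in $[-H,H]\times\widehat\Z$. At the finite places, this last requirement is a congruence modulo $i$.

Suppose that $g\in W(\Q)$ gives a pair of type $\tau$ and height at most $H$. At a finite place, its columns generate an integral lattice, which lies in a maximal one. At infinity, we diagonalise $\varphi_w\circ g$ by an orthogonal or unitary matrix. This produces $s\in\OO(\A)$ with $(su)^{-1}g\in\cB_H$ for all $u\in U$. By unfolding, the number of such pairs with any prescribed property is at most
\begin{equation}\label{unfold}
\vol(U)^{-1}\int_{[\OO]}\#\{g\in W(\Q)\cap s\cB_H\text{ of rank four, with that property}\}\,ds .
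\end{equation}
If the set under the integral is non-empty, then $L_s$ contains eight independent vectors of length $O(\sqrt{dH})$. By \eqref{covol}, the integrand is therefore always
\begin{equation}\label{trivial}
\ll T^{O(1)}\Delta^{-5/2}H^{20}.
\end{equation}

\begin{lem}\label{gauss}
Give each $N_w$ volume one. Then
\[
\vol(\cB_H)\ll T^\eps\,\iota(q)^{-14}\,i\gcd(\Delta,i^4)\,H^{20}.
\]
\end{lem}

\begin{proof}
By scaling, we may take $H=1$. Let $v=\infty$ or $v=p\mid i$. Put $\eta=\iota_v(q)^{-1}$ and $\lambda=(\lambda_w)_{w\mid v}$. Some bounded combination $u$ of $\theta_1/\lambda$ and $\theta_2/\lambda$ has size $\asymp1$ in every $K_w$, and is a unit if $v$ is finite. Let $\Lambda(x)=\det(u,x)$, computed in an integral or orthonormal basis of $K\otimes\Q_v$. Then $|\Lambda(\theta_j/\lambda)|\ll\eta$.

The form $\psi=\Lambda\circ\lambda^{-1}\varphi$ is a quadratic form in eight variables over $\Q_v$. For odd $p$, its determinant on $N_p$ has valuation $r=v_p(\Delta)\le4$. At $2$ and $\infty$, it is bounded with bounded inverse, and all powers of $p$ below are to be read as $1$.

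For $g\in\cB_1$, the fifteen coefficients of $\psi\circ g$ are $O(\eta)$. We detect this by additive characters, using a Fej\'er kernel and a Gaussian weight if $v=\infty$. The local volume is
\[
\ll\eta^{15}\int_{|S|\ll1/\eta}|G(S)|\,dS,
\]
where $S$ runs over symmetric $5\times5$ matrices and $G(S)$ is the Gauss integral of $S\otimes\psi$.

We complete squares, with a largest pivot at each stage. After one of finitely many integral substitutions, $S=L\operatorname{diag}(s_1,\dots,s_5)L^{\sf T}$ with $L$ unipotent and bounded. Then $dS=\prod_j|s_j|^{5-j}ds_j\,dL$, and $|G(S)|\ll\prod_{|s_j|>1}p^{r/2}|s_j|^{-4}$. The integrals over $s_1,\dots,s_5$ are bounded by constant multiples of
\[
p^{r/2}\eta^{-1},\quad p^{r/2}\eta^{-\eps},\quad1+p^{r/2-1},\quad1,\quad1 .
\]
So the local volume is $\ll\eta^{14-\eps}p^{r+1}$. Taking the product over $v$ gives the lemma.
\end{proof}

\begin{lem}\label{sieve}
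For each $k$, there is an $\eta>0$ with the following property. Let $L\subset\R^k$ be a lattice with successive minima in $[Y^{-\eta},Y^\eta]$. Let $\mathscr R$ be a semialgebraic set of bounded complexity in a ball of radius $O(Y)$. Prescribe a set of classes of density $\rho$ modulo $e\le Y^\eta$. For each $p$ in a set $\cP'$ of odd primes not dividing $e$, exclude a set of classes modulo $p$ of density $2/p+O(p^{-3/2})$. Then the number of remaining points in $L\cap\mathscr R$ is
\[
\ll\rho\,\frac{\vol\mathscr R}{\covol L}\prod_{p\in\cP',\,p\le Y}\Bigl(1-\frac2p\Bigr)+Y^{k-1/2}.
\]
\end{lem}

\begin{proof}
Davenport's lemma, applied in a reduced basis, counts the points in any residue class with error $O(Y^{k-1+O(\eta)})$. Now apply Selberg's upper bound sieve with the primes up to $Y^\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Part a) follows from \eqref{unfold}, \eqref{trivial} and Lemma~\ref{mass}.a).

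Let $\eta_1$ be small in terms of $\eta$, and $\delta$ small in terms of $\eta_1$. By \eqref{trivial} and Lemma~\ref{mass}, the $s$ with $\ell(s)<H^{-\eta_1}$ contribute $O(H^{20-\eta_1})$ to \eqref{unfold}. For the other $s$, Minkowski's second theorem shows that Lemma~\ref{sieve} applies to $L_s^5$, with $Y=\sqrt H$ and $e=i$. Without sifting, the main term is
\begin{align*}
\frac{\vol\cB_H}{\vol(U)(\covol L_s)^5}
&\ll(T\Delta)^\eps\cdot d^3\Delta^{3/2}\cdot\frac{T^{10}}{d^{10}\Delta^{5/2}}\cdot\frac{d^7}{T^{14}}\cdot i\gcd(\Delta,i^4)H^{20}\\
&=\omega(\tau)(T\Delta)^\eps H^{20}.
\end{align*}
The error terms are smaller by a power of $H$. This proves b).

For c), Lemma~\ref{inert} and \eqref{density} allow us to sift by all $p\in\cP$ with $p>p_0$ and $p\nmid i\Delta$. For $p\nmid 2dD$, twice the indicator function of $\cP$ is $\frac12(1+\chi_K(p))(1-\chi_D(p))$. Here $\chi_D$ and $\chi_K\chi_D$ are non-principal, and $\chi_K$ is principal exactly when $K=\Q\times\Q$.

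For a non-principal character $\chi$ modulo $m$, one has $|\sum_{p\le Y}\chi(p)/p|\le\eps\log m+O_\eps(1)$. Indeed, we estimate trivially up to $\exp(m^\eps)$ and use the Siegel--Walfisz theorem beyond that. So the product in Lemma~\ref{sieve} is $\ll(T\Delta)^\eps(\log H)^{-1/2}$ if $K$ is a field, and $\ll(T\Delta)^\eps(\log H)^{-1}$ otherwise.
\end{proof}

\section{Asymptotics for the sifted set}\label{sec5}

We now fix a type for which $K$ is a field. Let $S_0$ be a finite set of places that contains $\infty$ and the primes up to $p_0$. We take it so large that, outside $S_0$, the field $K$ is unramified, $a,D,i$ are units, $\lambda_w=1$ and $N_w=\cO_w^4$. Fix a finite set $S\supset S_0$, on which constants in this section may depend.

Put $\cP_S=\cP\setminus S$. Let $\A'$ be the restricted product of the $\Q_v$ with $v\notin\cP_S$. Let $\Z'\subset\Q$ be the principal ideal domain of numbers that are integral at all $p\in\cP_S$.

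We consider $W_m=V^m$ for $m=1,3,5$, together with maps $\pi_m:W_m\to V$. The map $\pi_1$ is the identity, and $\pi_3$ is the cross product:
\[
b(\pi_3(y),z)=\det(y_1,y_2,y_3,z).
\]
It factors through a linear map on $\bigwedge^3_\Q V$. The form $\Tr_{K/\Q}b$ and a $\Z$-basis of $\cO_K^4$ define a star operator $*:\bigwedge^5_\Q V\to\bigwedge^3_\Q V$. We put
\[
\pi_5(g)=\pi_3(*(g_1\wedge\dots\wedge g_5)),\qquad\nu_m=\varphi\circ\pi_m .
\]
We let $s\in\OO$ act on $W_5$ in the usual way, on $W_3$ through $N_{K/\Q}(\det s)\,s$, and on $W_1$ through $N_{K/\Q}(\det s)\det(s)\,s$. These two twists are automorphisms of $\OO$, and they make $*$ and the $\pi_m$ equivariant.

Let $W_m^\circ$ be the open set on which both geometric components of $\pi_m$ are non-zero. Thus $W_3^\circ$ consists of the $K$-independent triples, and $W_5^\circ$ of the injective $g$ of rank four. The complements have codimension at least two, so $W_m^\circ(\A')$ has full Haar measure in $W_m(\A')$.

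\begin{lem}\label{dual}
Let $p$ be odd and split in $K$, with $\varphi$ unimodular on $N_p=\cO_K^4\otimes\Z_p$. For $g\in N_p^5$, the element $\nu_5(g)$ is a unit if and only if $n(g)$ is a unit.
\end{lem}

\begin{proof}
We work modulo $p$, in $V'\oplus V''$. Both elements vanish if $g$ is not injective. Otherwise, let $\Lambda$ be the image of $g$. Then $n'(g)\neq0$ means that $\Lambda\cap V''$ is an anisotropic line. This space is the orthogonal complement, in $V''$, of the projection of $\Lambda^\perp$. So the condition says that this projection is a non-degenerate space of dimension three. That is equivalent to $\nu_5''(g)\ne0$. The other component is treated in the same way.
\end{proof}

For $s\in\OO(\A)$, define
\[
\cX_m(s)=\{x\in W_m(\Q):s_p^{-1}x\in N_p^m\text{ and }\nu_m(x)\text{ is a unit at }p,\text{ for all }p\in\cP_S\}.
\]
For large $Z$, let $\Omega_Z=\{s\in[\OO]:\ell(s)\geq1/\log Z\}$. We define measures on $W_m^\circ(\A')$ by
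\begin{equation}\label{mu}
\mu^\pm_{m,Z}(\Phi)=\frac{\sqrt{\log Z}}{Z^8}\int_{\Omega_Z}(1\pm\kappa(s))\sum_{x\in\cX_m(s)}\Phi(Z^{-1/m}s^{-1}x)\,ds .
\end{equation}
The scalar $Z^{-1/m}$ acts at the real place only. Finally, put $\chi(n)=\prod_{v\in S}\prod_{w\mid v}(D,n)_w$.

\begin{theo}\label{equi}
There is a constant $c_S>0$ such that, for both signs and every $\Phi\in C_c(W_5^\circ(\A'))$,
\[
\lim_{Z\to\infty}\mu^\pm_{5,Z}(\Phi)=c_S\int\Phi(g)\,\bigl(1+\chi(\nu_5(g))\bigr)\,dg .
\]
\end{theo}

We start with the upper bound. Modulo $p\in\cP_S$, the classes at which $\nu_m$ is not a unit have density $2/p+O(p^{-3/2})$. We apply Lemma~\ref{sieve} to products of a real box and a congruence class, and cover a compact set by finitely many of these. For every compact $\mathscr K\subset W_m(\A')$, this gives
\begin{equation}\label{apriori}
\#\{x\in\cX_m(s):Z^{-1/m}s^{-1}x\in\mathscr K\}\ll(\vol\mathscr K+o_{\mathscr K}(1))\frac{Z^8}{\sqrt{\log Z}},
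\end{equation}
uniformly for $s\in\Omega_Z$. Hence every sequence $Z\to\infty$ has a subsequence along which all the $\mu^\pm_{m,Z}$ converge vaguely. The limits have the form $\psi_m^\pm(x)\,dx$, with $\psi_m^\pm$ bounded.

We fix such a subsequence and a sign, which we omit from the notation. It suffices to show that
\begin{equation}\label{psi}
\psi_m=c_m(1+\chi\circ\nu_m),
\end{equation}
with constants $c_m>0$ that are independent of the subsequence and of the sign.

\begin{lem}\label{one}
Formula \eqref{psi} holds for $m=1$.
\end{lem}

\begin{proof}
Let $S_1\supset S$ be finite and disjoint from $\cP_S$. It suffices to treat products $\Phi=\prod\Phi_v$ of the following kind. For $v\in S_1$, the function $\Phi_v$ is continuous, with compact support in the set where $\varphi$ is invertible. At the other places, it is the indicator function of the vectors that are primitive in each $N_w$.

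By Lemma~\ref{mass}.b), the third successive minimum of $L_s$ is $\gg1$. So the sum in \eqref{mu} is $O(Z^8\ell(s)^{-2})$ for every $s$. By the same lemma, the integral of $\ell(s)^{-2}$ over the complement of $\Omega_Z$ is $O((\log Z)^{-2})$. We may therefore integrate over all of $[\OO]$.

We sort the vectors $x$ by $n=\varphi(x)\in K^\times$. Those with given $n$ form one $\OO(\Q)$-orbit, and we unfold the integral. For almost all $w$ above $\cP$, the space $x^\perp$ is isotropic over $K_w$. Then a product of two reflections that fix $x$ has $\kappa_w=-1$. So $\kappa$ is non-trivial on the adelic stabiliser of $x$, and the term containing $\kappa$ vanishes.

For the other term we use Siegel's formula, in the form that $\mathrm{SO}_3$ and $\mathrm{SO}_4$ have the same Tamagawa number \cite{We}. It shows that the integral is a fixed constant times the product of the local densities. At a place $w$ not above $S_1\cup\cP_S$, the density is $1-Nw^{-2}$ if $n$ is a unit, and $(1-Nw^{-2})(1+Nw^{-1})$ if $w\mid n$. Above $\cP_S$, it is $1+Nw^{-2}$ if $n$ is a unit and zero otherwise. Up to a positive constant depending on $S_1$, the whole integral is thus
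\begin{equation}\label{siegel}
Z^4\sum_{0\neq n\in\cO_{K,S_1}}\beta(n\cO_{K,S_1})\,\sigma(Z^{-2}n).
\end{equation}
Here $\sigma\in C_c(K_{S_1}^\times)$ is the density of the image of $\prod_{v\in S_1}\Phi_v\,dx$ under $\varphi$. Further, $\beta(\mathfrak n)=\prod_{\mathfrak p\mid\mathfrak n}(1+N\mathfrak p^{-1})$ if all primes dividing $\mathfrak n$ split in $K(\sqrt D)$, and $\beta(\mathfrak n)=0$ otherwise.

Let $\chi_0$ be the Hecke character of $K(\sqrt D)/K$. Its restriction to $K_{S_1}^\times$ is $\chi$. Let $\xi$ be a unitary Hecke character that is unramified outside $S_1$ and trivial on $\R_{>0}$. Then $\sum\beta(\mathfrak n)\xi(\mathfrak n)N\mathfrak n^{-u}$ equals $(L(u,\xi)L(u,\xi\chi_0))^{1/2}$ times an Euler product that converges absolutely for $\Re u>\frac12$. The Selberg--Delange method \cite[Chapter II.5]{Te} yields
\[
\sum_{N\mathfrak n\le y}\beta(\mathfrak n)\xi(\mathfrak n)=(c(\xi)+o(1))\frac y{\sqrt{\log y}},
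\]
where $c(1)=c(\chi_0)>0$ and $c(\xi)=0$ for all other $\xi$.

The idele class group modulo $\R_{>0}$ is compact, so Weyl's criterion applies. It shows that \eqref{siegel}, multiplied by $\sqrt{\log Z}/Z^8$, tends to a positive constant times
\[
\int\sigma(n)(1+\chi(n))\,dn=\int\prod_{v\in S_1}\Phi_v(x)\,(1+\chi(\varphi(x)))\,dx .
\]
The resulting constant $c_1$ does not depend on $S_1$, since the formulas for different $S_1$ describe the same measure.
\end{proof}

The groups $\SL_5$ and $\operatorname{R}_{K/\Q}\SL_3$ act from the right on $W_5$ and $W_3$, and they preserve $\pi_5$ and $\pi_3$. The next lemma is the central step.

\begin{lem}\label{ergodic}
Let $(m,G)$ be $(5,\SL_5)$ or $(3,\operatorname{R}_{K/\Q}\SL_3)$. Then $\psi_m$ is invariant under $G(\A')$.
\end{lem}

\begin{proof}
The sets $\cX_m(s)$ are stable under $G(\Z')$, so $\psi_m$ is invariant under this group. Let $\OO'$ be the restricted product of the $\OO(\Q_p)$ with $p\notin S\cup\cP$. The character $\kappa$ is trivial on $\OO'$. Translation by a fixed element of $\OO'$ changes $\Omega_Z$ by a set of volume $o(1)$. By \eqref{apriori}, the function $\psi_m$ is therefore also invariant under $\OO'$. We choose a Borel representative that is strictly invariant under $\OO'\times G(\Z')$, see \cite[Proposition B.5]{Zi}.

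For each $x$, the function $F_x(h)=\psi_m(xh)$ is bounded on $G(\A')/G(\Z')$. It is left invariant under
\[
\Gamma_x=\{\gamma\in G(\A'):x\gamma\in\OO'x\}.
\]
The adelic mixing theorem of Gorodnik, Maucourant and Oh \cite{GMO} states that the matrix coefficients of functions of mean zero in $L^2(G(\A)/G(\Q))$ tend to zero at infinity in $G(\A)$. By strong approximation, this space contains $L^2(G(\A')/G(\Z'))$. So $F_x$ is constant almost everywhere as soon as $\Gamma_x$ is unbounded. It remains to show that this is the case for almost all $x$.

Let $m=3$. For almost all $x$, there is a place $w$ above some $p\notin S\cup\cP$ at which the Gram matrix of $x$ is unimodular. Its special orthogonal group over $K_w$ is non-compact, and lies in $\Gamma_x$ by Witt's theorem.

Let $m=5$, and let $p\notin S$ split completely in $K(\sqrt D)$. By \eqref{density} and symmetry, the $g\in N_p^5$ that are good modulo $p$ and satisfy $0\ne n'(g)\in p\Z_p$ have measure $\gg1/p$. By the Borel--Cantelli lemma, almost every $x$ has this property at infinitely many $p$.

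At such a prime, let $r_p$ be the reflection in the vertex $v'$ with respect to $Q''$. It preserves $Q''$, and also $Q'$, whose radical is spanned by $v'$. Hence $-r_p\in\SL_5(\Q_p)$ lies in $\Gamma_x$. Now $p$ divides $Q''(v')$, while $v'$ is a smooth point of $Q''$ modulo $p$. So $-r_p\notin\SL_5(\Z_p)$. As this happens for infinitely many $p$, the group $\Gamma_x$ is unbounded.
\end{proof}

\begin{lem}\label{transfer}
Let $(m,G)$ be as in Lemma~\ref{ergodic}, or equal to $(3,\SL_3)$. Give $G(\Z')\backslash G(\A')$ volume one. For $\Phi\in C_c(W_m^\circ(\A'))$, put $\Phi^\natural(x)=\int_{G(\A')}\Phi(xh)\,dh$. Replace $\Phi$ by $\Phi^\natural$ and $\cX_m(s)$ by $\cX_m(s)/G(\Z')$ in \eqref{mu}. Along our subsequence, the resulting expression tends to $\int\Phi\,\psi_m\,dx$.
\end{lem}

\begin{proof}
The expression equals
\[
\int_{G(\Z')\backslash G(\A')}\mu_{m,Z}(\Phi(\,\cdot\,h))\,dh .
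\]
By Lemma~\ref{ergodic}, the integrand tends to $\int\Phi\,\psi_m\,dx$ for each $h$. We have to justify the passage to the limit.

Let $k=\Q$ or $K$ be the field over which $G$ is a special linear group. By strong approximation, we may take the finite part of $h$ to be integral. Up to a fixed denominator, the $x$ that occur are then $\cO_k$-linear maps of norm $O(Z^{1/m})$ from $h_\infty^{-1}\cO_k^m$ to $L_s$.

Let $\eta_2>0$ be small. If the shortest vector of $h_\infty^{-1}\cO_k^m$ has length at least $Z^{-\eta_2}$, then Lemma~\ref{sieve} shows that the integrand is $O(1)$. The remaining $h$ have measure $O(Z^{-\eta_2})$, by Siegel's mean value theorem.

For such an $h$, Minkowski's theorem provides $k$-independent vectors $u_1,\dots,u_m$ in the lattice with $\prod\|u_j\|\ll1$. Each $x$ is injective and is determined by the images of the $u_j$. For $s\in\Omega_Z$ and every $r>0$, the lattice $L_s$ has $O((r\log Z)^8)$ non-zero vectors of length at most $r$. So the integrand is $O((\log Z)^{41})$, and these $h$ contribute $o(1)$. Dominated convergence applies to the rest.
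\end{proof}

\begin{proof}[Proof of Theorem~\ref{equi}]
The lattice $L_s\otimes\Z'$ is self-dual for $b$ over $\cO_K\otimes\Z'$, and for $\Tr b$ over $\Z'$. In both senses, it has the same determinant as the standard lattice.

Let $z\in\cX_1(s)$. Its orthogonal complement in this lattice is a projective module of rank three with trivial determinant. So it has a basis $y$ with $\pi_3(y)=z$, which is unique up to $\SL_3(\cO_K\otimes\Z')$. Next, orthogonal complementation for $\Tr b$ matches the oriented primitive $\Z'$-sublattices of ranks five and three, and it is given by $*$. We obtain bijections
\[
\cX_3(s)/\SL_3(\cO_K\otimes\Z')\cong\cX_1(s),\qquad\cX_5(s)/\SL_5(\Z')\cong\cX_3(s)/\SL_3(\Z').
\]
They are induced by isomorphisms
\[
W_3^\circ/\operatorname{R}_{K/\Q}\SL_3\cong W_1^\circ,\qquad W_5^\circ/\SL_5\cong W_3^\circ/\SL_3,
\]
which respect the action of $\OO$, the functions $\nu_m$ and the dilations in \eqref{mu}.

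Torsors under special linear groups are Zariski locally trivial. So these isomorphisms also hold for the quotients of the spaces of $\A'$-points, and every continuous compactly supported function on a quotient has the form $\Phi^\natural$. In each case the two quotient measures agree up to a positive constant. Indeed, they come from volume forms that are invariant under a transitive group: $\operatorname{R}_{K/\Q}\SL_4$ on the non-zero vectors, and $\SL_8$ on the non-zero decomposable trivectors.

By Lemma~\ref{ergodic}, the densities $\psi_3$ and $\psi_5$ descend to these quotients. Lemma~\ref{transfer} and the first bijection show that $\psi_3$ is a fixed positive multiple of $\psi_1\circ\pi_3$. Lemma~\ref{transfer}, applied on both sides of the second bijection, then shows the same for $\psi_5$ and $\psi_1\circ\pi_5$. Together with Lemma~\ref{one}, this proves \eqref{psi}.
\end{proof}

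\section{Proof of the main theorem}\label{sec6}

We first treat a single type.

\begin{prop}\label{single}
For every type $\tau$, the limit $C_\tau=\lim_{H\to\infty}R_\tau(H)\sqrt{\log H}/H^{20}$ exists. It is zero if $K=\Q\times\Q$.
\end{prop}

\begin{proof}
By Proposition~\ref{uniform}.c), we may assume that $K$ is a field. Put $S=S_0\cup\{p\le P\}$ for large $P$, and $Z=H^{5/2}$.

\emph{First step.} For a smooth pair of type $\tau$ and height at most $H$, choose $g$ and $s$ with $\tilde g=s^{-1}g\in\cB_H$. Let $R_{\tau,S}(H)$ count the pairs with the following properties.

a) For all $p\notin S$, one has $\tilde g_p\in W_5^\circ(\Z_p)$. For all $p\in\cP_S$, the element $n(g)$ is a unit at $p$.

b) For all $v\in S$, the set $X(\Q_v)$ is non-empty and $\ev_v(\tilde g,\cdot)$ is constant.

c) The product $\epsilon(\tilde g)$ of these constants satisfies $\kappa(s)\epsilon(\tilde g)=-1$.

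These conditions do not depend on the choices. Indeed, under a), the element $\tilde g_p$ is unique up to the stabiliser of $N_p$, on which $\kappa$ is trivial by Lemma~\ref{content}.

We decompose the Haar measure on $\OO(\A)$ so that the stabiliser of each $N_p$ has volume one. Let $\rho_p$ be the indicator function of $N_p^5$. Let $\rho_\infty\geq0$ be continuous and compactly supported, and at least one on the real component of $\cB_1$. Define
\[
\Phi_v(g)=\rho_v(g)\Big/\int_{\OO(\Q_v)}\rho_v(sg)\,ds
\]
for those $g$ that give a pair with coefficients in $\Z_p$, respectively $[-1,1]$, and that satisfy a) or b) at $v$. For $v\in S$, this includes smoothness. Put $\Phi_v(g)=0$ otherwise, and $\Phi=\prod_{v\notin\cP_S}\Phi_v$. For $p\notin S$, the factor $\Phi_p$ is the indicator function of condition a). Unfolding and Lemma~\ref{dual} give the exact formula
\[
R_{\tau,S}(H)=\frac12\int_{[\OO]}\sum_{g\in\cX_5(s)}\bigl(1-\kappa(s)\epsilon(s^{-1}g)\bigr)\Phi(H^{-1/2}s^{-1}g)\,ds .
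\]

By \eqref{trivial} and Lemma~\ref{mass}.b), the complement of $\Omega_Z$ contributes $O(H^{20}/(\log H)^4)$. The $S$-components of $\Phi$ and $\epsilon\Phi$ are bounded, have bounded support, and are continuous outside a closed null set. In view of \eqref{apriori}, Theorem~\ref{equi} extends to these two functions. Since $\mu^+_{5,Z}$ and $\mu^-_{5,Z}$ have the same limit, the term containing $\kappa$ disappears. Thus $R_{\tau,S}(H)\sqrt{\log H}/H^{20}$ tends to
\begin{equation}\label{CtauS}
C_{\tau,S}=\frac{c_S}{\sqrt{10}}\int\Phi(g)\bigl(1+\chi(\nu_5(g))\bigr)\,dg .
\end{equation}

\emph{Second step.} Suppose that $\tilde g$ is good modulo every $p\notin S$. By Lemmas~\ref{content} and~\ref{inert}, the map $\ev_p(\tilde g,\cdot)$ takes the value $1$ at each such prime. It is constant at all of them exactly when a) holds. Moreover, $\prod_v\ev_v(g,\cdot)=\kappa(s)\prod_v\ev_v(\tilde g,\cdot)$. So the pair is counted by $R_\tau(H)$ if and only if it is counted by $R_{\tau,S}(H)$.

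Now consider a pair that is counted by only one of them. It fails to be good modulo some $p>P$. At every prime in $\cP_S$, it also avoids the classes in \eqref{density}. We bound the number of such pairs by \eqref{unfold}, and first fix $s$. Let $\eta_3>0$ be small. By Lemma~\ref{sieve}, the primes $P<p\le H^{\eta_3}$ contribute
\[
\ll\Bigl(\sum_{p>P}\frac{\sqrt{\log P}}{p^2}+o(1)\Bigr)\frac{H^{20}}{\sqrt{\log H}},
\]
with an implied constant independent of $s$ and $P$.

For larger primes we use Ekedahl's sieve in the form of \cite[Theorem 3.3]{Bh2}. It states that $O(Y^k/M+Y^{k-1})$ points of $\Z^k$ of size $O(Y)$ reduce into a fixed subscheme of codimension two modulo some prime $p>M$. By Lemma~\ref{good}, the primes $p>H^{\eta_3}$ therefore contribute $O_s(H^{20-\eta_3})$.

On $\Omega_Z$, the integrand in \eqref{unfold} is uniformly $O_P(H^{20}/\sqrt{\log H})$ by Lemma~\ref{sieve}. The complement of $\Omega_Z$ is negligible, as before. Fatou's lemma gives
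\begin{equation}\label{tail}
\limsup_{H\to\infty}\Bigl|\frac{R_\tau(H)\sqrt{\log H}}{H^{20}}-C_{\tau,S}\Bigr|\ll P^{-1/2}.
\end{equation}
Hence $C_{\tau,S}$ converges as $P\to\infty$, and its limit is $C_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We start from \eqref{sumtypes}, in which $E(H)\ll H^{35/2+\eps}$. Let $\delta$ be as in Proposition~\ref{uniform}, and let $\delta_1>0$ be much smaller. By Proposition~\ref{large}, the types with $T>H^{\delta_1}$ contribute $O(H^{20-\delta_1+\eps})$. Recall that $\Delta$ is a square. So Proposition~\ref{uniform}.a) bounds the contribution of the types with $T\le H^{\delta_1}$ and $\Delta>H^{\delta/2}$ by $H^{20-\delta/4+O(\delta_1)+\eps}$. Both bounds save a power of $H$.

Proposition~\ref{uniform}.c) applies to all remaining types. By \eqref{summable}, Proposition~\ref{single} and dominated convergence, $R_{\Br}(H)\sqrt{\log H}/H^{20}$ tends to
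\begin{equation}\label{C0}
C_0=\sum_\tau C_\tau<\infty .
\end{equation}
The same estimates show that the types with reducible $q$ contribute $O(H^{20}/\log H)$. Together with the bound for $E(H)$, this proves the second assertion. The positivity of $C_0$ is Lemma~\ref{positive} below.
\end{proof}

Theorem~\ref{cond} is an immediate consequence.

\begin{lem}\label{positive}
Let $\tau$ be given by $q=x^2+xy-55y^2$, $D=17$ and $a=1$. Then $C_\tau>0$.
\end{lem}

\begin{proof}
Here $K=\Q(\sqrt{13\cdot17})$, and we take $\theta_2=1$. The number $17$ is a square in $\R$, $\Q_2$ and $\Q_{13}$, and $13$ is a square in $\Q_{17}$. So $D$ is a square in $K_w$ unless $w$ lies above $\cP$. Above $\cP$, the form $\varphi$ is unimodular on $N_w=\cO_w^4$.

We first show that $c_S\geq c_{S_0}$. Take a non-zero test function $\Psi\geq0$ for $S_0$, supported where $\chi\circ\nu_5=1$. Extend it to a test function for $S$ by the indicator functions of $W_5^\circ(\Z_p)$, for $p\in S\cap\cP_{S_0}$. This can only increase \eqref{mu}. Theorem~\ref{equi} gives $2c_S\int\Psi\geq2c_{S_0}\int\Psi$.

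Next, for each $v\in S$, we find a set on which $\Phi_v$ is bounded below and the $v$-component of $\chi\circ\nu_5$ is $1$. Prescribe one column of $g$ to be isotropic and non-zero in each component. Then $X_g(\Q_v)\neq\emptyset$. For a Zariski dense open set of choices of the other columns, $X_g$ is smooth. Indeed, over the algebraic closure, any smooth $X_g$ with a marked point can be brought into this position by $\OO\times\mathrm{GL}_5$.

If $v\in S_0\setminus\cP$, all symbols at $v$ are trivial. A neighbourhood of a small multiple of such a $g$ is suitable.

If $p\in S_0\cap\cP$, we start from
\[
Q'=t_2t_3-t_4^2+Dt_1^2,\qquad Q''=t_2t_3-t_4^2+Dt_0^2 .
\]
This comes from an element $g\in N_p^5$ for which $n(g)$ is a unit and the column belonging to $t_2$ is isotropic. We perturb the other columns to make $X_g$ smooth. Near this point, the evaluation is constant by Lemma~\ref{content}, and $\nu_5$ is a unit by Lemma~\ref{dual}.

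If $p\in S\setminus S_0$, we take all $g\in N_p^5$ that are good modulo $p$ and for which $n(g)$ is a unit. By Lemma~\ref{inert}, we have $\Phi_p=1$ almost everywhere on this set. Its measure is $1-O(1/p)$, and at least $\frac12$ if $p_0$ is large.

Formula \eqref{CtauS} now gives $C_{\tau,S}\gg(\log P)^{-O(1)}$. For large $P$, this exceeds the error in \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nc}]
Let $R_\tau^{\rm loc}(H)$ count the smooth, everywhere locally soluble pairs of type $\tau$ and height at most $H$. Here $K$ need not be a field. We unfold as in the proof of Proposition~\ref{single}, with a weight $\Phi$ on $W(\A)$. This time, it imposes local solubility at $v\in S$ and goodness at all $p\notin S$.

For fixed $s$, lattice point counting and Ekedahl's sieve show that the sum over $g$ is asymptotic to $H^{20}\int\Phi/(\covol L_s)^5$. The bound \eqref{trivial} allows us to integrate over $s$. By Lemma~\ref{inert}.a), all pairs counted are everywhere locally soluble. The same sieve shows that the omitted pairs number $\ll(P^{-1}+o(1))H^{20}$. So $R_\tau^{\rm loc}(H)/H^{20}$ converges. The limit is positive, because $\int\Phi_v>0$ for all $v$ and $\int\Phi_p=1-O(p^{-2})$ for $p\notin S$.

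We sum over $\tau$ as in the proof of Theorem~\ref{main}, using Proposition~\ref{uniform}.b). By Proposition~\ref{uniform}.c), the pairs with $\alpha\in\Br\Q$ contribute $o(H^{20})$. Fact~\ref{VAV} and the bound for $E(H)$ complete the proof.
\end{proof}

\end{document}
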